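# Convergence of shape gradient and shape Newton methods for inverse obstacle problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Landweber, Levenberg–Marquardt and iteratively regularised Gauss–Newton iterations converge locally, at the optimal logarithmic rate, for the inverse potential problem and for the identification of a perfect conductor from one boundary measurement. The unknown boundary has finite Sobolev regularity, and no source condition or nonlinearity condition is assumed. The same holds for sound-soft scattering at one fixed frequency, with $d$ generic incident waves in $\mathbb R^d$, if a slack variable is added to the unknown. For one wave with nonvanishing boundary flux, it suffices to compute the Gauss–Newton step over $\mathbb C$ and take its real part.

## 1. Introduction

Paganini and Sturm [21] discretise a shape Newton method in a reproducing kernel Hilbert space (RKHS) and observe quadratic convergence for a model problem without a state equation. They leave PDE-constrained problems open, and suggest that the smoothness of the kernel may regularise ill-posed ones. The main ill-posed shape problems are those of recovering an obstacle from remote measurements, where the shape Hessian is compact [8]. For these problems it has not been known whether the standard iterations converge at all.

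**Previous results.** The general convergence theory requires one of the following:

- the tangential cone condition [11, 12], or a related factorisation or range invariance condition on the derivative [3, 6, 14];
- a Hölder source condition [2, 3], which for these problems amounts to analyticity [14];
- Hölder stability [5], which fails on Sobolev balls [7, 19].

Hohage [14] proved logarithmic rates for the Gauss–Newton method under a nonlinearity condition that was not verified for obstacles. Potthast [22] analysed a different Newton-type scheme that relies on analytic continuation across the boundary. Sini and Thành [23] use multi-frequency data. Kaltenbacher [16] and Kaltenbacher and Rundell [17] obtain exact range invariance, and convergence of frozen Newton methods, for extended formulations of certain coefficient and boundary identification problems.

Convergence of Newton methods in fixed-frequency inverse scattering is listed as open by Colton and Kress [4, Open Problem 3]. It is still reported as open in [15], which proves convergence to approximate stationary points for a discretised medium problem.

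**What is new.** We prove convergence to the true boundary in the infinite-dimensional problem, with matching upper and lower bounds on the rate. The tangential cone condition is in fact false here (Section 6). We replace it by a range invariance that holds approximately at each frequency scale $N$, with an exponentially small error. It costs a factor $N^{s+O(1)}$, where $s$ is the Sobolev index. A sharp stability estimate shows that the quadratic Taylor remainder gains $N^{-2s+O(1)}$. As in Nash–Moser theory, the gain wins for large $s$.

**Limits.** The results are local, require $s>d+7/2$, and assume exact PDE solves. For the two potential problems the iterations are unmodified. For scattering we do not prove convergence of the purely real least-squares iteration.

## 2. Setting and results

Let $d\in\{2,3\}$. Let $M\subset\mathbb R^d$ be a smooth closed hypersurface, $m$ a smooth vector field on $M$, and $I$ an open interval such that $(\theta,t)\mapsto\theta+tm(\theta)$ is a diffeomorphism of $M\times I$ onto an open set. For $\xi:M\to I$ put
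$$\Gamma_\xi=\{\theta+\xi(\theta)m(\theta):\theta\in M\}.$$
We identify functions on $\Gamma_\xi$ with functions on $M$. Star-shaped domains are the case $M=\mathbb S^{d-1}$, $m(\theta)=\theta$.

Put $\Lambda=(1-\Delta_M)^{1/2}$ and $\|h\|_t=\|\Lambda^th\|_{L^2(M)}$. Fix $s>d+7/2$, and let $X$ be $H^s(M)$ with any equivalent inner product. For example, $X$ may be the RKHS of a sufficiently smooth Wendland or Matérn kernel restricted to $M$ [9].

The true boundary is $\Gamma^\dagger=\Gamma_{\xi^\dagger}$ with $\xi^\dagger\in X$. We assume that it bounds a bounded open set $D^\dagger$ with connected exterior, and that $m$ points outward. For $\xi$ near $\xi^\dagger$, the surface $\Gamma_\xi$ bounds a set $D_\xi$ with outer normal $\nu$.

### The three problems

In the first two problems, $\Omega\supset\overline{D^\dagger}$ is a smooth bounded domain, $\Omega\setminus\overline{D^\dagger}$ is connected, and $\Sigma\subset\partial\Omega$ is open and nonempty. The unknown is $x=\xi$, and the data are $F(x)=\partial_\nu u|_\Sigma\in Y=L^2(\Sigma)$.

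**(P) Inverse potential problem** [13, 14]. Here $-\Delta u=\mathbf 1_{D_\xi}$ in $\Omega$ and $u=0$ on $\partial\Omega$.

**(E) Electrostatic imaging** [8]. Here $\Delta u=0$ in $\Omega\setminus\overline{D_\xi}$, $u=0$ on $\Gamma_\xi$, and $u$ equals a given smooth, nonnegative, nonzero function on $\partial\Omega$.

**(S) Sound-soft scattering.** Fix $\kappa>0$ and directions $\zeta_1,\dots,\zeta_J$. The total field $u=(u_1,\dots,u_J)$ solves $(\Delta+\kappa^2)u=0$ outside $D_\xi$, each $u_j-e^{i\kappa\zeta_j\cdot z}$ is radiating, and $u=b$ on $\Gamma_\xi$. The data are the far field patterns, in $Y=L^2(\mathbb S^{d-1};\mathbb C^J)$. The physical problem, and in particular the true field $u^\dagger$, has $b=0$. We assume:

$$\text{the vector }\partial_\nu u^\dagger\in\mathbb C^J\text{ vanishes nowhere on }\Gamma^\dagger. \tag{N}$$

Fix $\mathbf a\in C^\infty(M;\mathbb C^J)$ with $|\mathbf a|=1$ and $\operatorname{Re}(\bar{\mathbf a}\cdot\partial_\nu u^\dagger)>0$. A smooth approximation of the normalised flux of a nearby shape will do. The unknown is
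$$x=\xi\,\mathbf a+b\in X=H^s(M;\mathbb C^J),\qquad \xi=\operatorname{Re}(\bar{\mathbf a}\cdot x),$$
and $x^\dagger=\xi^\dagger\mathbf a$. Thus $b$ is a slack variable whose true value is zero. The idea of enlarging the unknown also appears in [16]. Complex spaces are regarded as real Hilbert spaces.

### The iterations

Let $y^\dagger=F(x^\dagger)$ and $\|y^\delta-y^\dagger\|\le\delta$. Write $T_x=F'(x)$ and $T_k=T_{x_k}$, and let $T^*$ denote the adjoint with respect to $X$.

The **Landweber iteration** is shape gradient descent in the metric of $X$:
$$x_{k+1}=x_k-\omega T_k^*(F(x_k)-y^\delta),\qquad 0<\omega<\|T_{x^\dagger}\|^{-2}.$$
It stops at the first index $k_*$ with $\|F(x_{k_*})-y^\delta\|\le\tau\delta$, where $\tau>2$.

In the two **Newton methods**, $x_{k+1}$ minimises
$$Q_k(x)=\|F(x_k)+T_k(x-x_k)-y^\delta\|^2+\alpha_k\|x-c_k\|_X^2,\qquad \alpha_k=\alpha_0\vartheta^k,$$
where $\alpha_0>0$ and $0<\vartheta<1$. The centre is $c_k=x_0$ for Gauss–Newton and $c_k=x_k$ for Levenberg–Marquardt. Both stop at the first $k_*$ with $\alpha_{k_*}\le\delta$.

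For $N\ge1$ define
$$\varepsilon(N)=e^{-N}\ \text{ in (P) and (E)},\qquad \varepsilon(N)=(eN)^{-N}\ \text{ in (S)}.$$
Let $N(\eta)$ be the inverse function, extended by $N(\eta)=1$ for $\eta>1/e$. For small $\delta$, $N(\delta)=\log(1/\delta)$ in (P) and (E), and $N(\delta)\asymp\log(1/\delta)/\log\log(1/\delta)$ in (S).

**Theorem 1.** For each of the three problems and each of the three iterations there are $\rho_0,C,c>0$ such that the following holds whenever $\|x_0-x^\dagger\|_X\le\rho\le\rho_0$ and $0\le t\le s$.

1. For exact data, $x_k\to x^\dagger$ in $X$. Moreover $\|x_k-x^\dagger\|_t\le C\rho N(\eta_k)^{t-s}$ for $k\ge1$, where $\eta_k=1/k$ for Landweber and $\eta_k=\alpha_k$ for the Newton methods.
2. For $0<\delta\le\delta_0(\rho)$, the iteration is well defined and terminates, and
$$\|x_{k_*}-x^\dagger\|_t\le C\rho\,N(\delta)^{t-s}. \tag{1}$$
Moreover $x_{k_*}\to x^\dagger$ in $X$ as $\delta\to0$.
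3. The rate (1) is optimal among all methods. For every small $\delta$ there are shapes $\xi_\pm$ with $\|\xi_\pm-\xi^\dagger\|_s\le\rho$ whose physical data differ by at most $\delta$, while $\|\xi_+-\xi_-\|_t\ge c\rho N(\delta)^{t-s}$.

**Theorem 2.** For the Gauss–Newton method, with $\rho_0$ small enough, the following also hold.

1. *Almost quadratic convergence.* Let $1<\beta<(2s-d-1)/(s+3/2)$; the upper bound tends to $2$ as $s\to\infty$. For exact data and $\alpha_k=\varepsilon(2^{\beta^k})^2$,
$$\|x_{k+1}-x^\dagger\|_t\le C\rho\,2^{-(s-t)\beta^k}.$$
2. *Kernel discretisation.* Let $X_{\mathsf h}\subset X$ be closed subspaces whose orthogonal projections $P$ satisfy $\|h-Ph\|_0\le C\mathsf h^s\|h\|_X$. If $Q_k$ is minimised over $x_0+X_{\mathsf h}$ and $\mathsf h\le c/N(\delta)$, then (1) holds, with $\rho_0$ and $C$ independent of $\mathsf h$.
3. *One incident wave, without slack.* In (S) with $J=1$, let $F$ be the physical map $\xi\mapsto u_\infty$, and extend $T_k$ complex-linearly. Let $\xi_{k+1}$ be the real part of the minimiser of $Q_k$ over $H^s(M;\mathbb C)$. Then parts 1 and 2 of Theorem 1 hold for $\xi_k$.

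The hypothesis of part 2 holds for the span of kernel translates at points of fill distance $\mathsf h$ [9]. Hence $O(N(\delta)^{d-1})$ kernel centres suffice for the optimal rate.

**Proposition 3.** For every obstacle as above, every $\kappa>0$ and every $J\ge d$, condition (N) holds for almost every $(\zeta_1,\dots,\zeta_J)$.

## 3. Convergence from three inequalities

Put $q=3/2$, and fix $p>(d+1)/2$ such that
$$\gamma:=s-2p-q>1.$$
Then $H^p(M)\subset C^1(M)$. Let $T_x^\sharp$ be the adjoint of $T_x$ with respect to $L^2(M)$, and set
$$|g|_{x,N}=\|T_x^\sharp g\|_0+\varepsilon(N)\|g\|,\qquad g\in Y.$$
The next proposition is proved in Section 4.

**Proposition 4.** There is a ball $U\subset X$ centred at $x^\dagger$ on which $F$ is $C^2$, the operators $T_x:L^2\to Y$ are uniformly bounded, and for all $N\ge1$,
$$\|h\|_0\le CN^{-1}\|h\|_1+C\varepsilon(N)^{-1}\|T_xh\|, \tag{A}$$
$$\|T_x^\sharp g\|_1\le CN\,|g|_{x,N}, \tag{B}$$
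$$|\langle F''(x)(h,h'),g\rangle|\le CN^q\|h\|_p\|h'\|_p\,|g|_{x,N}. \tag{C}$$

Constants are independent of $x\in U$, $N$, $\rho$ and $\delta$. We use the elementary bounds
$$N(e^{-t})\ge \frac{t}{\log(et)}\ \ (t\ge1),\qquad N(C\sqrt\eta)\ge cN(\eta),\qquad N(\vartheta\eta)\le N(\eta)+\log\frac1\vartheta .$$

### 3.1 Approximate range invariance

Put $\|h\|_{(N)}=\|h\|_X+N^s\|h\|_0$. By interpolation,
$$\|h\|_t\le CN^{t-s}\|h\|_{(N)}\qquad(0\le t\le s). \tag{2}$$
Let $\lambda$ be twice the constant in (B). Let $V_N$ be the span of the eigenfunctions of $\Lambda$ with eigenvalue at most $\lambda N$, and let $\Pi$ be the $L^2$-projection onto $V_N$. Define a norm on $Y$ by
$$[y]_{x,N}=\min_{w\in V_N}\Big(\|w\|_{(N)}+\varepsilon(N)^{-1}\|y-T_xw\|\Big).$$
The definition gives
$$|\langle y,g\rangle|\le[y]_{x,N}\big(\|T_x^*g\|_X+\varepsilon(N)\|g\|\big). \tag{3}$$

**Lemma 5.** Let $x,\tilde x\in U$ and $h\in X$.

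(a) $\|h\|_{(N)}\le C(\|h\|_X+\varepsilon(N)^{-1}\|T_xh\|)$.

(b) If $|\langle y,g\rangle|\le\eta|g|_{x,N}$ for all $g$, then $[y]_{x,N}\le CN^s\eta$. In particular, $[T_xh]_{x,N}\le CN^s\|h\|_0$.

(c) If $N^{p+q}\|\tilde x-x\|_p\le1$, then
$$|\langle(T_{\tilde x}-T_x)h,g\rangle|\le CN^q\|\tilde x-x\|_p\|h\|_p\,|g|_{x,N},$$
and hence $[(T_{\tilde x}-T_x)h]_{x,N}\le CN^{s+q}\|\tilde x-x\|_p\|h\|_p$.

*Proof.* (a) Apply (A) at $N'=\max(1,N/2)$, and note that $N^s\varepsilon(N')^{-1}\le C\varepsilon(N)^{-1}$. Insert
$$\|h\|_1\le\eta N\|h\|_0+(\eta N)^{1-s}\|h\|_s$$
with a small fixed $\eta$, and absorb the first term.

(b) By (B), $\|(1-\Pi)T_x^\sharp g\|_0\le\frac12|g|_{x,N}$. Therefore
$$m_x(g):=\|\Pi T_x^\sharp g\|_0+\varepsilon(N)\|g\|\quad\text{satisfies}\quad m_x(g)\le|g|_{x,N}\le2m_x(g).$$
Apply the Hahn–Banach theorem to the functional $(\Pi T_x^\sharp g,\varepsilon(N)g)\mapsto\langle y,g\rangle$, defined on a subspace of $V_N\times Y$. It yields $y=T_xw+\varepsilon(N)y'$ with $w\in V_N$ and $\|w\|_0,\|y'\|\le2\eta$. Finally, $\|w\|_{(N)}\le CN^s\|w\|_0$ on $V_N$.

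(c) Let $x_t=x+t(\tilde x-x)$. Testing (C) with $h'\in V_N$ gives
$$\Big\|\frac{d}{dt}\Pi T_{x_t}^\sharp g\Big\|_0\le CN^{p+q}\|\tilde x-x\|_p\,m_{x_t}(g)\le Cm_{x_t}(g).$$
Gronwall's inequality gives $|g|_{x_t,N}\le C|g|_{x,N}$ for $0\le t\le1$. Integrate (C) along the segment and apply (b). ∎

For $x=x^\dagger+e$, define the Taylor remainder
$$r(x)=y^\dagger-F(x)+T_xe=\int_0^1(T_x-T_{x^\dagger+te})e\,dt.$$
Lemma 5(c) gives
$$[r(x)]_{x,N}\le CN^{s+q}\|e\|_p^2\qquad\text{if }N^{p+q}\|e\|_p\le1. \tag{4}$$
By (2), there is therefore $c_0>0$ such that
$$[r(x)]_{x,N}\le CN^{-\gamma}\|e\|_{(N)}^2\qquad\text{if }\|e\|_{(N)}\le c_0. \tag{5}$$

**Lemma 6 (stability).** Let $\rho$ be small. If $\|e\|_X\le\rho$ and $\|F(x^\dagger+e)-y^\dagger\|\le\rho\,\varepsilon(N)$, then $\|e\|_{(N)}\le C\rho$.

*Proof.* The function $\phi(n)=\|e\|_{(n)}$ is continuous on $[1,N]$, and $\phi(1)\le C\rho$. Suppose $\phi(n)\le c_0$, and let $w$ attain $[r(x)]_{x,n}$. Then
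$$T_x(e-w)=(F(x)-y^\dagger)+(r(x)-T_xw).$$
Lemma 5(a) and (5) give $\phi(n)\le C_1(\rho+\phi(n)^2)$. Enlarge $C_1$ so that $\phi(1)\le C_1\rho$. For small $\rho$, the inequality excludes the value $\phi(n)=2C_1\rho$. By continuity, $\phi(N)<2C_1\rho$. ∎

From now on $e_k=x_k-x^\dagger$.

### 3.2 The Landweber iteration

Put $g_k=F(x_k)-y^\delta$, $R_k=\|g_k\|$ and $G_k=\|T_k^*g_k\|_X$.

**One step.** Suppose $\|e_k\|_X\le2\rho$ and $R_k>\tau\delta$. Then $R_k\le C\rho+R_k/2$, so $R_k\le L\rho\,\varepsilon(1)$ for a fixed $L\ge1$. Define $t_k\ge1$ and $N_k\ge1$ by
$$e^{-t_k}=\varepsilon(N_k)=R_k/(L\rho).$$
Since $\|F(x_k)-y^\dagger\|\le2R_k$, Lemma 6 gives
$$\|e_k\|_{(N_k)}\le C\rho. \tag{6}$$
We have $T_ke_k=g_k+(y^\delta-y^\dagger)+r(x_k)$. By (3) and (5),
$$\langle g_k,T_ke_k\rangle\ge(1-\tau^{-1}-C\rho)R_k^2-C\rho^2N_k^{-\gamma}G_k.$$
The left side is at most $2\rho G_k$. For small $\rho$ we obtain
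$$R_k^2\le C\rho\,G_k. \tag{7}$$
Expanding $\|e_k-\omega T_k^*g_k\|_X^2$, and using $\tau>2$ and $\omega G_k^2\le R_k^2$, we also obtain
$$\|e_{k+1}\|_X^2+cR_k^2\le\|e_k\|_X^2+C\rho^2N_k^{-\gamma}G_k. \tag{8}$$

Next, $\|g_k-\omega T_kT_k^*g_k\|^2\le R_k^2-\omega G_k^2$. Since $F''$ is bounded and $R_k\le C\rho$,
$$R_{k+1}\le R_k-\frac{\omega G_k^2}{2R_k}+CG_k^2\le(1-s_k)R_k,\qquad s_k:=\frac{\omega G_k^2}{4R_k^2}\le\frac14 .$$
Thus $t_{k+1}\ge t_k+s_k$. Also, (7) gives $G_k\le C\rho s_k$.

**Summation.** We argue as in Łojasiewicz's length estimate. Suppose the hypotheses above hold at steps $k,\dots,l$. The intervals $[t_j,t_j+s_j)$ are disjoint, so
$$\sum_{j=k}^lN_j^{-\gamma}G_j\le C\rho\,\Theta(t_k),\qquad \Theta(t):=\int_t^\infty\Big(\frac{\log(eu)}u\Big)^\gamma du. \tag{9}$$
The integral is finite because $\gamma>1$. Summing (8) gives
$$\|e_{l+1}\|_X^2+c\sum_{j=k}^lR_j^2\le\|e_k\|_X^2+C\rho^3\Theta(t_k). \tag{10}$$
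Take $k=0$. For small $\rho$, induction shows that $\|e_l\|_X\le2\rho$ for all $l\le k_*$, and that $\sum_{j<k_*}R_j^2\le C\rho^2$.

If $\delta>0$, the iteration therefore stops. At that index $\|F(x_{k_*})-y^\dagger\|\le(\tau+1)\delta\le\rho\sqrt\delta$ for small $\delta$. Lemma 6 and (2) give (1).

If $\delta=0$, monotonicity gives $R_k\le C\rho/\sqrt{k+1}$, and (6) gives the stated rate. If some $R_k$ vanishes, Lemma 6 with $N\to\infty$ gives $x_k=x^\dagger$.

**Convergence in $X$.** Let $\delta=0$ and assume that all $R_k>0$. The errors are bounded in $X$ and tend to zero in $L^2$, so $e_l\rightharpoonup0$ in $X$.

For $j\le l$, (6) gives $\|e_j\|_p,\|e_l\|_p\le C\rho N_j^{p-s}$. Since
$$T_je_l-g_l=\int_0^1(T_j-T_{x^\dagger+te_l})e_l\,dt,$$
Lemma 5(c) gives $[T_je_l-g_l]_{x_j,N_j}\le C\rho^2N_j^{-\gamma}$. By (3) and $R_l\le R_j$,
$$|\langle x_{j+1}-x_j,e_l\rangle_X|\le CR_j^2+C\rho^2N_j^{-\gamma}G_j=:a_j .$$
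By (9) and (10), $\sum a_j<\infty$. Hence
$$\|e_l\|_X^2\le|\langle e_k,e_l\rangle_X|+\sum_{j\ge k}a_j .$$
Letting $l\to\infty$ and then $k\to\infty$ shows that $e_l\to0$ in $X$.

Now let $\delta\to0$. Fix $k$ no larger than the first index, if any, at which the exact residual vanishes. The $k$-th iterate depends continuously on the data, and $k\le k_*$ for small $\delta$. By (10),
$$\limsup_{\delta\to0}\|x_{k_*}-x^\dagger\|_X^2\le\|e_k\|_X^2+C\rho^3\Theta(t_k),$$
where the right side refers to exact data and $\Theta(\infty)=0$. The right side can be made arbitrarily small by the choice of $k$.

### 3.3 The Newton methods

Now put $N_k=N(\sqrt{\alpha_k})$ and $N_{-1}=N_0$. Then
$$\varepsilon(N_k)\le\sqrt{\alpha_k}\le C\varepsilon(N_k),\qquad N_{k-1}\le N_k\le CN_{k-1}^\beta .$$
Here $\beta=1$ for geometric $\alpha_k$, and otherwise $\beta$ is as in Theorem 2(1). Take $p$ so close to $(d+1)/2$ that
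$$\gamma_\beta:=2(s-p)-\beta(s+q)>0.$$
Note that $\gamma_1=\gamma$. Since $s>2p+q$, we also have $\beta(p+q)\le s-p$.

**One step.** Let $\mu_k=[r(x_k)]_{x_k,N_k}$, attained at $w_k$. Put $\tilde x_k=x^\dagger+w_k$ and $d_k=x_{k+1}-\tilde x_k$. The linearised residual at $\tilde x_k$ equals $T_kw_k-r(x_k)+y^\dagger-y^\delta$. Hence
$$\big(Q_k(\tilde x_k)/\alpha_k\big)^{1/2}\le B_k:=\|c_k-x^\dagger\|_X+\mu_k+\delta/\sqrt{\alpha_k}. \tag{11}$$
Since $x_{k+1}$ minimises the quadratic $Q_k$,
$$\|d_k\|_X^2+\|T_kd_k\|^2/\alpha_k=\big(Q_k(\tilde x_k)-Q_k(x_{k+1})\big)/\alpha_k\le B_k^2. \tag{12}$$
With Lemma 5(a), this gives
$$\|e_{k+1}\|_X\le B_k+\mu_k,\qquad\|e_{k+1}\|_{(N_k)}\le C_2B_k. \tag{13}$$

**Induction.** Choose $K\ge3C_2$, independent of $\rho$, such that $\|e_0\|_{(N_0)}\le K\rho$. We claim that for $k\le k_*$,
$$\|e_k\|_{(N_{k-1})}\le K\rho,\qquad\|c_k-x^\dagger\|_X\le2\rho. \tag{14}$$
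Assume this up to some $k<k_*$. By (2), $\|e_k\|_p\le CK\rho N_{k-1}^{p-s}$. Thus (4) applies for small $\rho$, and
$$\mu_k\le CK^2\rho^2N_{k-1}^{-\gamma_\beta}. \tag{15}$$
The stopping rule gives $\sum_{j<k_*}\delta/\sqrt{\alpha_j}\le C\sqrt\delta$. Hence $B_k\le3\rho$ for small $\rho$ and $\delta\le\delta_0(\rho)$, and (13) gives the first bound in (14) at $k+1$.

The second bound is trivial for Gauss–Newton. For Levenberg–Marquardt, (13) reads
$$\|e_{k+1}\|_X\le\|e_k\|_X+2\mu_k+\delta/\sqrt{\alpha_k}. \tag{16}$$
Since $N_j\ge cj/\log(2+j)$ and $\gamma>1$, summation gives
$$\|e_{k+1}\|_X\le\rho+CK^2\rho^2+C\sqrt\delta\le2\rho.$$
This proves (14). By (2), it gives the rates in Theorem 1(1), Theorem 1(2) and Theorem 2(1). It also gives weak convergence in $X$.

**Convergence in $X$ for Gauss–Newton.** By (11),
$$\|x_{k+1}-x_0\|_X\le\|x^\dagger-x_0\|_X+\mu_k+\delta/\sqrt{\alpha_k}.$$
The last two terms tend to zero as $k\to\infty$ with $\delta=0$, and also as $\delta\to0$ with $k=k_*-1$. Together with weak convergence, this gives strong convergence.

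**Convergence in $X$ for Levenberg–Marquardt.** Let $\delta=0$. By (15) and (16), $\|e_k\|_X$ converges to some $\ell$. Then $\|d_k\|_X\to\ell$, and (12) forces $\eta_k':=\|T_kd_k\|/\sqrt{\alpha_k}\to0$.

The normal equations give $x_{j+1}-x_j=-T_j^*\lambda_j$, where $\alpha_j\lambda_j$ is the linearised residual at $x_{j+1}$. By (11),
$$\|T_j^*\lambda_j\|_X+\varepsilon(N_j)\|\lambda_j\|\le C\rho.$$
For $j\le l$, the $H^p$ norms of $e_j$, $e_l$ and $d_l$ are at most $C\rho N_j^{p-s}$. Writing $T_jd_l=(T_j-T_l)d_l+T_ld_l$ and using Lemma 5(c), we get
$$[T_jd_l]_{x_j,N_j}\le CN_j^{-\gamma}+C\eta_l'\vartheta^{(l-j)/2}.$$
Apply (3) and sum over $k\le j\le l$:
$$|\langle e_{l+1}-e_k,d_l\rangle_X|\le C\sum_{j\ge k}N_j^{-\gamma}+C\eta_l'.$$
As $l\to\infty$, the left side tends to $\ell^2$, because $d_l\rightharpoonup0$ and $d_l-e_{l+1}\to0$. Letting $k\to\infty$ gives $\ell=0$.

For noisy data and fixed $k$, (16) gives
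$$\|e_{k_*}\|_X\le\|e_k\|_X+C\sum_{j\ge k}N_{j-1}^{-\gamma}+C\sqrt\delta .$$
Let $\delta\to0$, using continuity of the $k$-th iterate in the data, and then let $k\to\infty$.

### 3.4 Discretisation: proof of Theorem 2(2)

Fix $k<k_*$, and write $N=N_k$ and $T=T_k$. Then $N\mathsf h\le c$. Put $h_0=\tilde x_k-x_0$.

Given $h_i$, Lemma 5(b) yields $h_{i+1}$ and $y_i$ with
$$T(h_i-Ph_i)=Th_{i+1}+\varepsilon(N)y_i,$$
$$\|h_{i+1}\|_{(N)}+\|y_i\|\le C(N\mathsf h)^s\|h_i\|_X\le\tfrac12\|h_i\|_X,$$
provided $c$ is small. Also $\|h_i-Ph_i\|_{(N)}\le C\|h_i\|_X$.

Put $\tilde x_k'=x_0+\sum_{i\ge0}Ph_i\in x_0+X_{\mathsf h}$. Summing the identities above gives
$$\|\tilde x_k'-\tilde x_k\|_{(N)}+\varepsilon(N)^{-1}\|T(\tilde x_k'-\tilde x_k)\|\le C\|h_0\|_X\le C(\rho+\mu_k).$$
Use $\tilde x_k'$ in place of $\tilde x_k$ in (11) and (12). This gives $\|e_{k+1}\|_{(N_k)}\le C_2'B_k$ with $C_2'$ independent of $\mathsf h$. The induction (14) then goes through with $K\ge3C_2'$. ∎

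### 3.5 Optimality: proof of Theorem 1(3)

The argument is a dimension count, in the spirit of [7, 19]. Put $N=N(\delta)$ and $T=T_{x^\dagger}$. If $\|e\|_{(N)}\le\rho$, Lemma 5(b) and (c) give $[F(x^\dagger+e)-y^\dagger]_{x^\dagger,N}\le C\rho$. Hence
$$\operatorname{dist}\big(F(x^\dagger+e)-y^\dagger,\;TV_N\big)\le C\rho\delta .$$

By Weyl's law, $\dim V_N\le CN^{d-1}$. For a large fixed $\lambda'$, the space $Z$ spanned by the real scalar eigenfunctions of $\Lambda$ with eigenvalues in $[N,\lambda'N]$ therefore has dimension greater than $\dim V_N$.

For $h\in Z$, put $e=h$ in (P) and (E), and $e=h\mathbf a$ in (S). On the sphere $\|h\|_0=c\rho N^{-s}$ in $Z$, with $c$ small, we have $\|e\|_{(N)}\le\rho$ and $\|h\|_s\le\rho$. By the Borsuk–Ulam theorem there is an $h$ on this sphere for which $F(x^\dagger+e)$ and $F(x^\dagger-e)$ have the same projection onto $TV_N$.

The data of $\xi_\pm=\xi^\dagger\pm h$ thus differ by at most $2C\rho\delta\le\delta$. On the other hand, $\|h\|_t\ge N^t\|h\|_0=c\rho N^{t-s}$. ∎

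## 4. Proof of Proposition 4

Since $X\subset C^5(M)$, the surfaces $\Gamma=\Gamma_\xi$ are uniformly $C^5$ for $x$ in a small ball $U$. We use standard elliptic regularity and the mapping properties of the single layer potential [20], with constants uniform on $U$. Write $D=D_\xi$, and set $\kappa=0$ in (P) and (E). In (S), take the origin in $D^\dagger$ and let $\Omega=B_{4R}$ be a large ball. Scalar estimates are applied to each of the $J$ components.

The *outer condition* means $w=0$ on $\partial\Omega$ in (P) and (E), and the radiation condition in (S). We use the following operators.

- $\mathcal Gf$ solves $-(\Delta+\kappa^2)w=f$ with the outer condition and no obstacle.
- $\mathcal S\psi=\mathcal G(\psi\,\delta_\Gamma)$ is the single layer potential.
- $W\varphi$ solves the homogeneous equation outside $D$, with the outer condition and trace $\varphi$ on $\Gamma$.
- $Ow$ is $\partial_\nu w|_\Sigma$, or the far field pattern of $w$.

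For $f$ compactly supported in $\Omega$,
$$\langle O\mathcal Gf,g\rangle=\operatorname{Re}\,f(v_g).$$
In (P) and (E), $-v_g$ is the harmonic extension of $g\mathbf 1_\Sigma$. In (S), $v_g$ is a constant multiple of the Herglotz wave $\int e^{-i\kappa\zeta\cdot z}\bar g(\zeta)\,d\zeta$. In all cases $(\Delta+\kappa^2)v_g=0$ in $\Omega$, and each derivative of $v_g$ is bounded by $C\|g\|$ on compact subsets.

### 4.1 The derivatives of $F$

Put $n=2$ in (P), and $n=3$ in (E) and (S). Let $\pi(\theta+tm(\theta))=\theta$. Let $\chi$ be a smooth cutoff equal to $1$ near $\Gamma^\dagger$ and supported close to it. The map
$$\Phi_x=\mathrm{id}+\chi\cdot\big((\xi-\xi^\dagger)m\big)\circ\pi$$
is affine in $x$, and is a diffeomorphism taking $D^\dagger$ to $D$. We claim that
$$\langle F(x),g\rangle=\langle y_0,g\rangle+\operatorname{Re}\,\ell_x(v_g\circ\Phi_x), \tag{17}$$
where $y_0$ is fixed and $x\mapsto\ell_x\in H^{n-2}(D^\dagger)'$ is real analytic near $x^\dagger$ in the $C^1(M)$ norm.

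In (P), $\ell_x$ is integration against $\det D\Phi_x$.

In (E) and (S), the function $\hat u=u\circ\Phi_x$ solves a variational problem on the fixed domain $\Omega\setminus\overline{D^\dagger}$. In (S) this problem carries the Dirichlet-to-Neumann condition on $\partial\Omega$. Its coefficients in $L^\infty$ and its Dirichlet data in $H^{1/2}$ are analytic in $x\in C^1$, and the operator is invertible at $x^\dagger$. Extend $\hat u$ into $D^\dagger$ by $\chi\cdot(b\circ\pi)$, with $b=0$ in (E). Then $\hat u\in H^1(\Omega)$ is analytic in $x$.

The distribution $f=-(\Delta+\kappa^2)(\hat u\circ\Phi_x^{-1})$ is supported in $\overline D$, and $u$ equals $\mathcal Gf$ plus the field without obstacle. After a change of variables, $f(v)=\ell_x(v\circ\Phi_x)$, where $\ell_x\in H^{-1}(\Omega)$ is analytic in $x$ and supported in $\overline{D^\dagger}$. Such a distribution is a functional on $H^1(D^\dagger)$. This proves (17).

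It follows from (17) that $F$ is smooth. Differentiating twice gives
$$|\langle F''(x)(h,h'),g\rangle|\le C\|h\|_{C^1}\|h'\|_{C^1}\|v_g\|_{H^n(D)}. \tag{18}$$

The first derivative is the usual domain derivative (compare [13, 18]). It is obtained by differentiating the source in (P), and the boundary condition $u(\theta+\xi m)=b$ in (E) and (S):

- In (P), $T_xh=O\mathcal S(A_xh)$ with $A_xh=(m\cdot\nu)h$.
- In (E), $T_xh=OW(A_xh)$ with $A_xh=-(m\cdot\nabla u)h$.
- In (S), $T_xh=OW(A_xh)$ with $A_xh=h-\operatorname{Re}(\bar{\mathbf a}\cdot h)(\mathbf a+m\cdot\nabla u)$.

The maps $A_x$ act pointwise. Their coefficients are bounded in $C^1$ and depend continuously on $x$ in $C^0$.

At $x^\dagger$ they are invertible. In (P) this is transversality, and in (E) it is Hopf's lemma. In (S) it follows from the choice of $\mathbf a$ and the identity
$$\operatorname{Re}(\bar{\mathbf a}\cdot A_{x^\dagger}h)=-(m\cdot\nu)\operatorname{Re}(\bar{\mathbf a}\cdot\partial_\nu u^\dagger)\operatorname{Re}(\bar{\mathbf a}\cdot h).$$
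After shrinking $U$, the maps $A_x$ are therefore uniform isomorphisms of $L^2$ and of $H^1$.

Define
$$\psi_g=v_g|_\Gamma\ \text{ in (P)},\qquad\psi_g=\partial_\nu v_g-\partial_\nu W(v_g|_\Gamma)\ \text{ in (E) and (S)}.$$
Green's formula gives $\langle OW\varphi,g\rangle=\operatorname{Re}\int_\Gamma(\varphi\,\partial_\nu v_g-v_g\,\partial_\nu W\varphi)$. The exterior Dirichlet-to-Neumann map is symmetric, so in all three cases
$$\langle T_xh,g\rangle=\operatorname{Re}\int_\Gamma A_xh\cdot\psi_g .$$
Hence $T_x$ is uniformly bounded on $L^2$, and
$$\|T_x^\sharp g\|_i\asymp\|\psi_g\|_i\qquad(i=0,1). \tag{19}$$

In (E) and (S) we have $v_g=\mathcal S\psi_g$ in $D$. Indeed, the function equal to $v_g$ inside and to $W(v_g|_\Gamma)$ outside is continuous across $\Gamma$, satisfies the outer condition, and has flux jump $\psi_g$. In (P), $v_g$ is the harmonic extension of $\psi_g$ to $D$. Elliptic regularity therefore gives, in all cases,
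$$\|v_g\|_{H^n(D)}\asymp\|\psi_g\|_{3/2},\qquad\|v_g\|_{H^{n-1}(D)}\asymp\|\psi_g\|_{1/2}. \tag{20}$$

### 4.2 A frequency estimate

The sharp powers of $N$ in (A) and (B) both come from the next lemma. It is a version for parallel surfaces of the frequency monotonicity of Almgren and Garofalo–Lin [10].

**Lemma 7.** Let $\sigma$ be a $C^3$ function with $|\nabla\sigma|=1$ on the closure of a collar $\{-2a<\sigma<a\}$ whose level sets are closed hypersurfaces. Let $v\not\equiv0$ be an $H^1$ solution of $(\Delta+\kappa^2)v=0$ in the collar. For $0\le t\le a$ put
$$H(t)=\int_{\sigma=t}|v|^2+\int_{-2a<\sigma<t}|v|^2,\qquad E(t)=\int_{-a<\sigma<t}|\nabla v|^2 .$$
Then, with constants depending only on $a$, $\kappa$ and the bounds on the geometry,
$$c\,\frac{E(0)}{H(0)}-C\le\log\frac{H(a)}{H(0)}\le C\,\frac{E(a)}{H(a)}+C .$$

*Proof.* By unique continuation, $H>0$. Put $I(t)=\operatorname{Re}\int_{\sigma=t}\bar v\,\partial_\sigma v$, where $\partial_\sigma=\nabla\sigma\cdot\nabla$. Interior estimates bound the integrals of $|v|^2$ and $|\nabla v|^2$ over $\{\sigma=-a\}$ by $CH(t)$. For $0<t<a$, Green's formula and differentiation give
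$$I=E+O(H),\qquad H'=2I+O(H),\qquad I'=\int_{\sigma=t}|\nabla v|^2+O(H).$$
Rellich's identity states that
$$\operatorname{div}\big(|\nabla v|^2\nabla\sigma-2\operatorname{Re}(\partial_\sigma\bar v\,\nabla v)\big)=O(|\nabla v|^2+|v|^2).$$
Integrate it over $\{-a<\sigma<t\}$ and apply the Cauchy–Schwarz inequality:
$$I'\ge2\int_{\sigma=t}|\partial_\sigma v|^2-C(E+H)\ge\frac{2I^2}H-C(E+H).$$
Choose $C_0$ so that $\mathcal N:=I/H+C_0\asymp1+E/H$. Then
$$\mathcal N'=\frac{I'}H-\frac{IH'}{H^2}\ge-C\mathcal N .$$
Hence $c\,\mathcal N(0)\le\mathcal N(t)\le C(1+E(a)/H(a))$ for $0\le t<a$, using the continuity of $E$ and $H$ at $a$. Now integrate $(\log H)'=2\mathcal N+O(1)$. ∎

Fix a small $a>0$ such that the signed distance to $\Gamma$ is uniformly $C^3$ within distance $5a$ of $\Gamma$. Put
$$D'=\{\operatorname{dist}(\cdot,D^\dagger)<4a\}\Subset\Omega,\qquad \mathcal K=\{a/4\le\operatorname{dist}(\cdot,D^\dagger)\le4a\},$$
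$$\Omega'=\{z\in\Omega:\operatorname{dist}(z,D^\dagger)>a/8\}.$$
For small $a$, the set $\Omega'$ is connected. In (S) we take $D'\subset B_{R/2}$. Shrink $U$ so that $|\Phi_x-\mathrm{id}|<a/16$.

**Lemma 8.** For $L,N\ge1$ the following hold.

(a) If $w$ solves the homogeneous equation outside $D$ and satisfies the outer condition, then
$$\|w\|_{L^2(\mathcal K)}\le\varepsilon(CL)^{-1}\|Ow\|+Ce^{-L}\|w\|_{L^2(\Omega')}.$$

(b) If $v$ is a partial derivative of $v_g$ of order at most two, then
$$\|v\|_{L^2(D')}\le e^{CN}\big(\|v\|_{L^2(D)}+\varepsilon(N)\|g\|\big).$$

*Proof.* Interior Hölder stability for the Cauchy problem, and propagation of smallness [1], give
$$\|w\|_{L^2(\mathcal K)}\le C\eta^{\theta_0}\|w\|_{L^2(\Omega')}^{1-\theta_0}$$
for some $\theta_0\in(0,1)$. Here $\eta=\|Ow\|$ in (P) and (E), and $\eta=\|w\|_{L^2(B_{3R}\setminus B_{2R})}$ in (S). By Young's inequality,
$$\|w\|_{L^2(\mathcal K)}\le e^{CL}\eta+e^{-L}\|w\|_{L^2(\Omega')}. \tag{21}$$
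In (P) and (E) this is (a), while (b) follows from $\|v\|_{L^2(D')}\le C\|g\|$.

In (S), expand in spherical harmonics of degree $l$, and put $\mu=l+d/2-1$. As $\mu\to\infty$,
$$J_\mu(t)\sim\frac{(t/2)^\mu}{\Gamma(\mu+1)},\qquad|H^{(1)}_\mu(t)|\sim\frac{\Gamma(\mu)}{\pi}\Big(\frac2t\Big)^\mu,$$
uniformly for $0<t\le4\kappa R$. Also $H^{(1)}_\mu$ has no positive zeros. Thus for $2R\le r\le3R$,
$$|H^{(1)}_\mu(\kappa r)|\le C^{l+1}l!\qquad\text{and}\qquad|H^{(1)}_\mu(\kappa r)|\le C2^{-l}|H^{(1)}_\mu(\kappa R)|.$$
The norm $\|Ow\|$ is a constant multiple of the $\ell^2$ norm of the expansion coefficients of $w$. Using the first bound for $l\le L'$ and the second for $l>L'$ gives
$$\eta\le\varepsilon(CL')^{-1}\|Ow\|+C2^{-L'}\|w\|_{L^2(\partial B_R)}.$$
The last norm is at most $C\|w\|_{L^2(\Omega')}$. Insert this in (21), with $L'$ a large multiple of $L$, to obtain (a).

For (b), $v$ is a Herglotz wave whose density has norm at most $C\|g\|$. Let $B_r$ be a fixed ball contained in every $D$. By the asymptotics of $J_\mu$, the $L^2(B_R)$ norm of the degree-$l$ part of $v$ is at most $C^{l+1}$ times its $L^2(B_r)$ norm. It is also at most $C^{l+1}/l!$ times the norm of the degree-$l$ part of the density. Use the first bound for $l\le N$ and the second for $l>N$. Since $\sup_{l>N}C^{l+1}/l!\le e^{C'N}\varepsilon(N)$, orthogonality gives (b). ∎

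### 4.3 Proof of (A)

Suppose $0<\|\varphi\|_1\le N\|\varphi\|_0$, and let $w=W\varphi$. Then
$$\|w\|_{H^1(\Omega\setminus\overline D)}^2\le C\|\varphi\|_{1/2}^2\le CN\|\varphi\|_0^2 .$$
Apply Lemma 7 to $w$ with $\sigma=a-\operatorname{dist}(\cdot,D)$, so that $\Gamma=\{\sigma=a\}$. We have $H(a)\ge c\|\varphi\|_0^2$ and $E(a)/H(a)\le CN$. Interior estimates give $H(0)\le C\|w\|^2_{L^2(\mathcal K)}$. The upper bound in the lemma therefore gives
$$\|\varphi\|_0\le e^{CN}\|w\|_{L^2(\mathcal K)}.$$
Apply Lemma 8(a) with $L$ a large multiple of $N$, and absorb the last term. We obtain
$$\|\varphi\|_0\le\varepsilon(CN)^{-1}\|OW\varphi\|\qquad\text{if }\|\varphi\|_1\le N\|\varphi\|_0. \tag{22}$$

In (P) we need (22) with $\mathcal S$ in place of $W$. Let $\|\psi\|_1\le N\|\psi\|_0$ and $\varphi=\mathcal S\psi|_\Gamma$. Then $\|\varphi\|_0\asymp\|\psi\|_{-1}$ and $\|\varphi\|_1\le C\|\psi\|_0$. The inequality $\|\psi\|_0^2\le\|\psi\|_1\|\psi\|_{-1}$ gives $\|\psi\|_0\le CN\|\varphi\|_0$. So (22) applies to $\varphi$ with $CN$ in place of $N$. Since $OW\varphi=O\mathcal S\psi$, it yields $\|\psi\|_0\le\varepsilon(CN)^{-1}\|O\mathcal S\psi\|$ with a larger $C$.

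Each component $\varphi$ of $A_xh$ either satisfies the hypothesis of (22) or has $\|\varphi\|_0\le N^{-1}\|\varphi\|_1$. Hence, in all three problems,
$$\|h\|_0\le CN^{-1}\|h\|_1+C\varepsilon(CN)^{-1}\|T_xh\|.$$
Replacing $N$ by $\max(1,N/C)$ gives (A).

### 4.4 Proof of (B) and (C)

Let $v\not\equiv0$ be a partial derivative of $v_g$ of order at most two. Apply Lemma 7 with $\sigma$ the signed distance to $\Gamma$, negative in $D$. Put
$$\mathcal B=\|v\|_{L^2(\Gamma)}^2+\|v\|_{L^2(D)}^2+\varepsilon(N)^2\|g\|^2 .$$
Then $H(0)\le\mathcal B$. By interior estimates and Lemma 8(b), $H(a)\le e^{CN}\mathcal B$. The lower bound in Lemma 7 gives
$$E(0)\le CH(0)\Big(N+\log\frac{\mathcal B}{H(0)}\Big)\le CN\mathcal B .$$
Interior estimates control $\nabla v$ on the rest of $D$, so $\|v\|^2_{H^1(D)}\le CN\mathcal B$. The trace inequality $\|v\|_{L^2(\Gamma)}^2\le C\|v\|_{L^2(D)}\|v\|_{H^1(D)}$ now yields
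$$\|v\|_{H^1(D)}\le CN\big(\|v\|_{L^2(D)}+\varepsilon(N)\|g\|\big).$$
Sum over derivatives of order at most $n-1$, and use (20):
$$\|\psi_g\|_{3/2}\le CN\big(\|\psi_g\|_{1/2}+\varepsilon(N)\|g\|\big).$$
Insert $\|\psi_g\|_{1/2}\le\|\psi_g\|_0^{2/3}\|\psi_g\|_{3/2}^{1/3}$, and apply Young's inequality and (19). This gives
$$\|\psi_g\|_{3/2}\le CN^{3/2}|g|_{x,N}. \tag{23}$$
Interpolating (23) with the $L^2$ norm gives $\|\psi_g\|_1\le CN|g|_{x,N}$, which is (B) by (19). Finally, (18), (20) and (23) give (C) with $q=3/2$.

This proves Proposition 4, and with it Theorem 1 and parts 1 and 2 of Theorem 2. ∎

## 5. The remaining statements on scattering

**Proof of Theorem 2(3).** At a physical point $x=\xi\mathbf a$, the complex-linear extension of the derivative is
$$T^{\mathbb C}h=OW\big(-(m\cdot\nabla u)h\big).$$
By (N), the multiplier is invertible near $\xi^\dagger$. The proofs of (19), (A) and (B) used only this form of the derivative, so they apply to $T^{\mathbb C}$. In particular, the quantities $|g|_{x,N}$ formed with $T^{\mathbb C}$ and with $T_x$ are comparable.

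Parts (a) and (b) of Lemma 5 use only (A) and (B), so they hold for $T^{\mathbb C}$. The physical points form a linear subspace, so the remainder $r(x)$ is the same for the physical and the enlarged problem. The first estimate of Lemma 5(c) then shows that (4) holds with the norm $[\,\cdot\,]_{x,N}$ formed from $T^{\mathbb C}$.

Consequently (11)–(13) hold for the complex minimiser. Taking its real part does not increase its distance to $\xi^\dagger$ or to $\xi_0$ in any of the norms used. The induction and the proof of strong convergence in Section 3.3 are unchanged. ∎

**Proof of Proposition 3.** Let $\phi(z,\zeta)$ be the flux at $z\in\Gamma^\dagger$ for the incident direction $\zeta$. It is real analytic in $\zeta$ with values in $C^1(\Gamma^\dagger)$.

We first show that $\phi(z,\cdot)\not\equiv0$ for each $z$. Since $H^{3/2}(\Gamma^\dagger)\subset C(\Gamma^\dagger)$, the formula
$$f(v)=\big(\partial_\nu v-\partial_\nu W(v|_{\Gamma^\dagger})\big)(z)$$
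defines $f\in H^{-3}(\mathbb R^d)$, supported in $\Gamma^\dagger$. If $\phi(z,\cdot)\equiv0$, then $f$ annihilates all plane waves of wave number $\kappa$, so $\mathcal Gf$ has zero far field. By Rellich's lemma and unique continuation, $\mathcal Gf\in H^{-1}(\mathbb R^d)$ is supported in $\overline{D^\dagger}$.

Let $v\in H^3(\mathbb R^d)$ extend $(\mathcal S1)|_{D^\dagger}$. The jump relation gives $f(v)=1$. On the other hand, $(\Delta+\kappa^2)v\in H^1$ vanishes in $D^\dagger$, so it is an $H^1$ limit of test functions supported outside $\overline{D^\dagger}$. Thus $f(v)=-(\mathcal Gf)\big((\Delta+\kappa^2)v\big)=0$, a contradiction.

By analyticity, at each zero of $\phi$ some $\zeta$-derivative of $\operatorname{Re}\phi$ or $\operatorname{Im}\phi$, taken in a chart, vanishes and has nonzero $\zeta$-gradient. So the zero set of $\phi$ is covered by countably many sets $\{\phi_i=0,\ \nabla_\zeta\phi_i\ne0\}$ with $\phi_i\in C^1$.

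The set of $(z,\zeta_1,\dots,\zeta_J)$ with $\phi(z,\zeta_j)=0$ for all $j$ is therefore covered by countably many $C^1$ manifolds of dimension $(d-1)+J(d-1)-J$. For $J\ge d$ this is less than $J(d-1)$. Its projection to $(\mathbb S^{d-1})^J$ is thus a null set. ∎

## 6. The tangential cone condition fails

The classical theory [11, 12] assumes
$$\|F(x)-F(x^\dagger)-T_{x^\dagger}(x-x^\dagger)\|\le\eta\,\|F(x)-F(x^\dagger)\|$$
near $x^\dagger$, with $\eta$ small. In the simplest instance of (P), this holds for no finite $\eta$.

Let $d=2$, $\Omega=B_3$ and $\Sigma=\partial\Omega$, and let $D^\dagger$ be the unit disc. Let $x_j$ describe the domain $\{r<(1+t\cos j\theta)^{1/2}\}$ with $t=j^{-s-1}$. Then $x_j\to x^\dagger$ in $X$.

This domain lies in $B_2$, has area $\pi$, and has $j$-fold symmetry. Only Fourier modes of order at least $j$ contribute to $F(x_j)-F(x^\dagger)$, so its norm is $O((2/3)^j)$. But
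$$|\langle T_{x^\dagger}(x_j-x^\dagger),1\rangle|=\Big|\int_0^{2\pi}\big((1+t\cos j\theta)^{1/2}-1\big)\,d\theta\Big|\asymp t^2=j^{-2s-2},$$
which decays only polynomially.
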